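\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}

\title[Satellite knots with large wrapping number]{On the crossing number of satellite knots\\ with large wrapping number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\crn}{\operatorname{cr}}
\newcommand{\wrn}{\operatorname{wr}}
\newcommand{\dd}{\partial}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{conj}{Conjecture}
\newtheorem{cor}{Corollary}

\begin{document}

\begin{abstract}
An old conjecture asserts that a satellite knot has a larger crossing number than its companion. We prove this for all companions and all patterns whose wrapping number exceeds an absolute constant. In fact, the ratio of the two crossing numbers tends to infinity with the wrapping number, uniformly in the companion and the pattern. The ratio is also bounded below by a constant times a fixed positive power of the winding number.
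\end{abstract}

\maketitle

\section{Introduction}

Horst Schubert showed in 1954 that the bridge number of a satellite knot is at least that of its companion multiplied by the wrapping number~\cite{Schu54}. Much less is known about the crossing number.

Let $C$ be a non-trivial knot in $S^3$, let $V$ be a tubular neighbourhood of~$C$, and let $K$ be a knot in the interior of~$V$. The \emph{wrapping number} of $K$ in $V$ is the least number of points in which $K$ meets a meridional disk of~$V$. The \emph{winding number} is the absolute value of the algebraic intersection number of $K$ with such a disk. The wrapping number is never less than the winding number, and it can be arbitrarily large when the winding number is zero. If the wrapping number is positive and $K$ is not a core of~$V$, then $K$ is a \emph{satellite} with \emph{companion}~$C$. We write $\crn$ for the crossing number.

\begin{conj}\label{con:sat}
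If $K$ is a satellite with companion $C$, then $\crn(K)>\crn(C)$.
\end{conj}

This is Conjecture~3 in Malyutin's paper~\cite{Mal16}. See also \cite[p.\,118]{Ad94}, \cite[Problem~1.67]{Kir97}, and \cite[Problem~1.2]{K3}. The table lists earlier lower bounds for $\crn(K)$ that apply to every companion. In it, $w$ is the wrapping number, $w_{\mathrm{alg}}$ is the winding number, and $g$ is the genus.

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|}
\hline
Freedman and He \cite{FH91} & $w_{\mathrm{alg}}^2\cdot g(C)$\vphantom{$L^{L^L}$}\\
Ketchell \cite{Ket26} & $\frac25\,(w^2\crn(C))^{1/11}$\vphantom{$L^{L^L}$}\\
Lackenby \cite{La14} & $10^{-13}\crn(C)$\vphantom{$L^{L^L}_{L_L}$}\\
\hline
\end{tabular}
\caption{Lower bounds for the crossing number of a satellite}
\end{table}

None of these bounds yields Conjecture~\ref{con:sat} for any fixed value of~$w$, however large. The first two are not bounded below by a positive multiple of $\crn(C)$, and the third does not improve with~$w$. Our main theorem gives a bound that is linear in $\crn(C)$ and does improve with~$w$.

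\begin{thm}\label{T1}
For every $\lambda>0$ there exists $w_0$ such that
$$\crn(K)\ \ge\ \lambda\cdot\crn(C)$$
whenever $K$ is a satellite with companion $C$ and wrapping number at least~$w_0$.
\end{thm}

The number $w_0$ depends on $\lambda$ only. Taking $\lambda=2$ gives the following.

\begin{cor}\label{C1}
Conjecture~\ref{con:sat} holds for all but finitely many values of the wrapping number.
\end{cor}

For the winding number we obtain polynomial growth.

\begin{thm}\label{T2}
There exist absolute constants $c>0$ and $\alpha>0$ such that
$$\crn(K)\ \ge\ c\cdot w_{\mathrm{alg}}^{\alpha}\cdot\crn(C)$$
whenever $K$ is a satellite with companion $C$ and winding number $w_{\mathrm{alg}}$.
\end{thm}

Section~\ref{sec:rems} collects remarks on related work and on the limits of these results. In Section~\ref{sec:idea}, we explain the idea of the proof and deduce both theorems from Proposition~\ref{P}, which has three assertions. Section~\ref{sec:normal} prepares the normal surface theory needed for the first two assertions, and these are proved in Sections~\ref{sec:i} and~\ref{sec:ii}. The third assertion is proved in Section~\ref{sec:iii}, using the topological lemmas of Section~\ref{sec:supports} and the combinatorial lemma of Section~\ref{sec:comb}. Section~\ref{sec:add} treats iterated satellites.

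We work in the PL category. Constants implied by $O(\cdot)$ are absolute. We use Dehn's lemma and the normalization of incompressible surfaces in their standard forms (see \cite{Hem76,Mat07}).

\section{Remarks}\label{sec:rems}

\subsection*{Genericity of hyperbolic knots}
Malyutin~\cite{Mal16} proved that Conjecture~\ref{con:sat} is incompatible with the conjecture that almost all prime knots are hyperbolic. Belousov and Malyutin~\cite{BM19} later refuted the latter unconditionally. Their argument avoids the crossing number conjectures of~\cite{Mal16} and does not decide them.

\subsection*{Special companions}
Conjecture~\ref{con:sat} is known for untwisted Whitehead doubles of adequate knots of writhe zero \cite{KL23}, for cables of adequate knots \cite{KM24}, and for sufficiently twisted members of certain twist families \cite{BaM24}. Corollary~\ref{C1} puts no condition on the companion.

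\subsection*{What is not proved}
We obtain nothing new for small wrapping numbers. In particular, we do not treat connected sums, which are the satellites of wrapping number one. We do not estimate $w_0$ and~$\alpha$. The proof gives an enormous $w_0$ and a tiny~$\alpha$, far from the bound $w^2\crn(C)$ proposed in \cite[Problem~1.2]{K3}.

\subsection*{Sources of the methods}
Putting the companion torus in normal form over a diagram and discarding its parallelity bundle is due to Lackenby~\cite{La09,La14}. We redo this in the form we need, and we use his bound from the table as a black box. The clustering in Section~\ref{sec:i} is a crude form of region growing~\cite{LR99}. Section~\ref{sec:comb} uses the Vitali covering argument and random partitions in the style of~\cite{CKR05}. The use of depth-first search in Lemma~\ref{L:chain} is standard in the theory of tree-depth~\cite{NO12}. The main new ingredient is assertion~(iii) of Proposition~\ref{P}.

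\section{The idea of the proof of Theorem~\ref{T1}}\label{sec:idea}

A diagram of $K$ with $n$ crossings gives a spine of the companion solid torus with $O(n)$ edges. If every meridional disk meets the $1$-skeleton many times, then the $1$-skeleton is highly redundant: a small fraction of its edges already meets every meridional disk. These few edges give a new satellite of $C$ with far fewer than $n$ crossings, and Lackenby's bound applies to it.

\subsection*{Definitions. Graphs}
A \emph{graph} in $S^3$ is a finite embedded graph with all valences at most~$4$. A knot is regarded as a graph with one edge. We write $|G|$ for the number of edges of~$G$. The \emph{size} of a diagram of a graph is the number of crossings plus the number of edges.

If a graph $G$ lies in the interior of a solid torus $V$, then $\wrn(G,V)$ is the least number of points in which $G$ meets a meridional disk in general position. We say that $G$ is \emph{essential} in $V$ if $\wrn(G,V)>0$.

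\subsection*{Definition. $m$-Knotted solid tori}
Let $m>0$. A solid torus $V\subset S^3$ is \emph{$m$-knotted} if every knot with non-zero winding number in $V$ has crossing number at least~$m$.

Such a solid torus is knotted. Any solid torus lying in it with non-zero winding number is also $m$-knotted. Lackenby's theorem \cite[Theorem~1.1]{La14} states that $\crn(K)\ge 10^{-13}\crn(C)$ for every satellite $K$ with companion~$C$. Hence a tubular neighbourhood of a non-trivial knot $C$ is $m$-knotted for $m=10^{-13}\crn(C)$.

\subsection*{Definition. Sparse spines}
A \emph{sparse spine} of a solid torus $U$ is a $2$-complex $Y$ in the interior of $U$ such that

-- $U$ is a regular neighbourhood of $Y$;

-- the $1$-skeleton $G$ of $Y$ is a graph in the above sense;

-- the $2$-cells of $Y$, called \emph{faces}, are attached along closed walks in $G$, and these walks together traverse each edge at most three times.

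There is no bound on the length of a face. The graph $G$ is connected and carries $\pi_1(U)$. So it contains a simple cycle with non-zero winding number in~$U$.

\begin{prop}\label{P}
There exist absolute constants $\alpha>0$ and $a\ge1$ for which the following assertions hold.

{\rm(i)} A knot with winding number $w\ge1$ in an $m$-knotted solid torus has crossing number at least $\frac12 m w^{\alpha}$.

{\rm(ii)} Let a graph $\Gamma$ have a diagram of size $N$ and be essential in an $m$-knotted solid torus~$V$. Then there is a solid torus $U$, lying with some winding number $p\ge1$ in an $m$-knotted solid torus, and a sparse spine of $U$ whose $1$-skeleton $G$ has these properties: $|G|\le aN$, and every subgraph $H\subset G$ has a diagram with at most $a|H|$ crossings. If $\Gamma$ is a knot, then moreover
$$\wrn(\Gamma,V)\ \le\ a\cdot p\cdot\wrn(G,U).$$

{\rm(iii)} For every $\eps>0$ there exists $W$ with the following property. If $G$ is the $1$-skeleton of a sparse spine of a solid torus $U$ and $\wrn(G,U)\ge W$, then $G$ has a subgraph $H$ that is essential in $U$ and satisfies $|H|\le\eps|G|$.
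\end{prop}

\subsection*{Remark}
In assertion~(iii), we find an essential subgraph but not necessarily an essential cycle. The subgraph may, for instance, be a necklace of rings each of which lies in a ball.

\begin{proof}[Proposition~{\rm\ref{P}} implies Theorems~{\rm\ref{T1}} and~{\rm\ref{T2}}]
Put $m=10^{-13}\crn(C)$. Theorem~\ref{T2} follows at once from assertion~(i).

For Theorem~\ref{T1}, put $n=\crn(K)$ and $\mu=10^{13}\lambda$. We must show that $n\ge\mu m$ when the wrapping number $w$ of $K$ is large. Apply assertion~(ii) to $K$, with $N\le 2n$, to obtain $U$, $p$, and~$G$. A simple cycle of $G$ with non-zero winding number in $U$ has at most $2a^2n$ crossings. It has winding number at least $p$ in an $m$-knotted solid torus. By assertion~(i),
$$2a^2n\ \ge\ \tfrac12mp^{\alpha}.$$
So we may assume that $p^\alpha\le 4a^2\mu$. Then $\wrn(G,U)\ge w/(ap)$ tends to infinity with~$w$.

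Put $\eps=1/(4a^4\mu)$. If $w$ is large enough in terms of $\mu$, assertion~(iii) gives a subgraph $H$ that is essential in $U$, with $|H|\le2\eps an$. It has a diagram of size at most $2a|H|$, and $U$ is $m$-knotted. Apply assertion~(ii) again, this time to~$H$. We get a graph with at most $2a^2|H|$ edges. It contains a knot that has at most $2a^3|H|$ crossings and non-zero winding number in an $m$-knotted solid torus. Therefore
$$m\ \le\ 2a^3|H|\ \le\ 4\eps a^4n\ =\ n/\mu.\qedhere$$
\end{proof}

\section{Normal solid tori}\label{sec:normal}

Let $\Gamma$ be a graph with a connected diagram of size $N$ on $S^2$. After subdividing its edges, extend the projection to a triangulation of $S^2$ with $O(N)$ triangles and bounded valences. To do this, insert a collar in each region and triangulate the remaining polygon by a zigzag.

Regard $S^3$ as $S^2\times[0,1]$ with two cones attached, and cut each prism into three tetrahedra. This gives a triangulation $\mathcal T$ of $S^3$ with five tetrahedra over each triangle. All vertices except the two apexes have bounded valence. We place $\Gamma$ in the $1$-skeleton of $\mathcal T$: it lies in $S^2\times\{0\}$, except that each overpass goes up to $S^2\times\{1\}$. The \emph{weight} of a surface is the number of its intersections with the edges of~$\mathcal T$.

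Let $U$ be a solid torus that contains $\Gamma$ in its interior and whose boundary is normal with respect to~$\mathcal T$. The pieces in which $U$ meets the tetrahedra, triangles, edges, and vertices of $\mathcal T$ give a decomposition of $U$ into $0$-, $1$-, $2$-, and $3$-handles, respectively. A handle is \emph{parallel} if its piece lies between two normal disks of the same type, between two normal arcs of the same type, or between two points of $\dd U$ on an edge.

Every handle of higher index that meets a parallel handle is itself parallel. Hence the parallel handles form an $I$-bundle $\mathcal B$ over a compact surface, and every component of $\mathcal B$ contains a $2$-handle. The horizontal boundary of $\mathcal B$ lies in~$\dd U$. The rest of its boundary consists of annuli properly embedded in $U$, which we call the \emph{vertical annuli}. They miss the edges of~$\mathcal T$, and $\mathcal B$ misses~$\Gamma$.

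The non-parallel $0$- and $1$-handles form a regular neighbourhood of a graph $G(U)$, which may be disconnected. The cores of the vertical annuli and the attaching curves of the non-parallel $2$-handles give closed walks in $G(U)$. We call these walks the \emph{faces} of $G(U)$.

\begin{lem}\label{L:normal}
{\rm(a)} The graph $G(U)$ has $O(N)$ edges and valences at most~$4$. Its faces together traverse each edge at most three times.

{\rm(b)} A subgraph of $G(U)$ with $h$ edges has a diagram with $O(h)$ crossings. A closed walk of length $h$ that traverses each edge $O(1)$ times is homotopic in $U$ to a knot with $O(h)$ crossings.

{\rm(c)} If $\Gamma$ is a knot, then it is isotopic in $U\sm\mathcal B$ to a curve that lies in the non-parallel $0$- and $1$-handles and runs over each $1$-handle $O(1)$ times.
\end{lem}

\begin{proof}
(a) A triangle of $\mathcal T$ contains at most four non-parallel pieces. A piece of a tetrahedron meets each of the four triangles in at most one piece. A piece of a triangle meets each of the three sides in at most one piece.

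(b) We may assume that $G(U)$ crosses each triangle only at its barycentre or at fixed points near its vertices. Up to isotopy fixing these points, the part of $G(U)$ in a tetrahedron is then one of finitely many graphs. Indeed, it depends only on which disk types occur and on which non-parallel pieces belong to~$U$. So we may draw $G(U)$ with $O(1)$ straight segments in each tetrahedron. Only $O(1)$ segments lie over each triangle of $S^2$. After a small perturbation, each segment therefore takes part in $O(1)$ crossings. The same holds for a perturbed walk of bounded multiplicity.

(c) Push $\Gamma$ slightly off the $1$-skeleton of $\mathcal T$. The vertices on $\Gamma$ have bounded valence, so we can make the new curve cross each triangle $O(1)$ times. It crosses only pieces that contain a vertex of $\mathcal T$, and these are non-parallel. Finally, make the $2$- and $3$-handles so thin that they miss the curve.
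\end{proof}

\section{Proof of assertion $\rm(i)$ of Proposition~\ref{P}}\label{sec:i}

It suffices to find an absolute constant $c\ge2$ with the following property.

\smallskip
$(*)$ \emph{If $K$ has winding number $w\ge c$ in a knotted solid torus $V$, then $V$ contains a knot with winding number at least $w/c$ and crossing number at most $\crn(K)/2$.}
\smallskip

Indeed, applying $(*)$ exactly $\lfloor\log_c w\rfloor$ times gives a knot with non-zero winding number in~$V$. If $V$ is $m$-knotted, it follows that $\crn(K)\ge 2^{\lfloor\log_cw\rfloor}m\ge\frac12mw^\alpha$ with $\alpha=\log_c2$.

Put $n=\crn(K)$ and build $\mathcal T$ from a minimal diagram of~$K$. The torus $\dd V$ is incompressible in $S^3\sm K$, so we may assume that it is normal. Put $G=G(V)$ and $E=|G|=O(n)$. Let $\varphi$ generate $H^1(V;\Z)$. By Lemma~\ref{L:normal}(c), $K$ is homotopic to a closed walk $\kappa$ in $G$ that traverses each edge $O(1)$ times. We have $|\varphi(\kappa)|=w$.

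Without its $3$-handles, $V$ is homotopy equivalent to $G$ with compact connected surfaces attached along the faces. These surfaces are the bases of the components of $\mathcal B$ and the cores of the non-parallel $2$-handles. The oriented boundary of each orientable one is a $1$-cycle in $G$, which we call a \emph{relation}.

\begin{claim}\label{cl:rel}
Let $\psi\in H^1(G;\Q)$ vanish on all relations. Then $\psi$ is a rational multiple of $\varphi|_G$. If $\psi$ is integral, then $2\psi$ is an integer multiple of $\varphi|_G$. Moreover, $\varphi$ is non-zero on at most two of the faces that make up any one relation.
\end{claim}

\begin{proof}
The obstruction to extending a class over an attached surface $F$ lies in $H^2(F,\dd F)$. For orientable $F$, it is the value of the class on the relation. For non-orientable $F$, it vanishes over $\Q$ and has order at most two over~$\Z$. This proves the first two statements.

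A component of the horizontal boundary of $\mathcal B$ is a connected subsurface of the torus $\dd V$. So all but at most two of its boundary curves bound disks in~$\dd V$. This proves the last statement.
\end{proof}

Fix a small absolute constant $\eps>0$, to be specified below, and put $r=\eps E$. We divide the vertices of $G$ into \emph{clusters}. If $r<4$, each vertex is a cluster. Otherwise, we remove clusters from the graph one at a time, as follows. Choose a vertex of the remaining graph.

-- If its whole component lies within distance $r$ of it, this component is the next cluster.

-- If not, there is an integer $j\in[r/2,r)$ such that at most $4/\eps$ edges join the vertices at distance $j$ from it to those at distance $j+1$. The ball of radius $j$ is the next cluster.

\noindent
A cluster of the second kind contains at least $r/2$ edges, so there are at most $2/\eps$ of them. Call an edge a \emph{cut edge} if it joins different clusters. In all cases there are at most $8/\eps^2$ cut edges.

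Each cluster has a rooted spanning tree of depth at most~$r$. Represent $\varphi|_G$ by an integral cocycle that vanishes on these trees. A \emph{segment} is a subwalk of a face or of $\kappa$ that has length at most $r$ and lies in one cluster. Let $u$ be the largest value of $|\varphi|$ on a segment.

Suppose that $u>0$. Closing up a segment through the tree gives a closed walk of length at most $3r$ and bounded multiplicity. By Lemma~\ref{L:normal}(b), $V$ then contains a knot with winding number $u$ and $O(\eps n)$ crossings. We choose $\eps$ so that this number of crossings is at most~$n/2$. Thus $(*)$ follows from the next claim.

\begin{claim}
We have $w=O(u+1)$.
\end{claim}

\begin{proof}
Let $x$ be the vector of values of $\varphi$ on the cut edges. Only $O(1)$ relations traverse cut edges, and $\varphi$ vanishes on each of them. This gives a system $Ax=b$. The matrix $A$ has bounded size and bounded integer entries. Each entry of $-b$ is the sum of $\varphi$ over the part of a relation that lies in the clusters.

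By Claim~\ref{cl:rel}, only $O(1)$ faces contribute to $b$. Their total length is at most $3E$, so their parts in the clusters split into $O(1)$ segments. Hence $b=O(u)$. In the same way, the part of $\kappa$ in the clusters contributes $O(u)$ to $\varphi(\kappa)$.

There are only finitely many possible matrices $A$. So the system has a rational solution $x'=O(u)$, and $\ker A$ has a basis of integer vectors of size $O(1)$. Extend the vectors of $\ker A$ by zero to cocycles on~$G$. These cocycles vanish on all relations.

If all of them are cohomologous to zero, then $(x-x')(\kappa)=0$. We may then replace $x$ by $x'$ in computing $\varphi(\kappa)$, and we get $w=O(u)$.

Otherwise, some basis vector $y$ represents a non-zero class. By Claim~\ref{cl:rel}, $2y$ is cohomologous to a non-zero integer multiple of $\varphi|_G$. Hence $w\le2|y(\kappa)|=O(1)$.
\end{proof}

\section{Proof of assertion $\rm(ii)$ of Proposition~\ref{P}}\label{sec:ii}

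By deleting components of $\Gamma$ and changing $V$, we may assume that $\Gamma$ is \emph{minimal}: no proper union of its components is essential in any $m$-knotted solid torus. If $\Gamma$ is a knot, nothing needs to be changed.

Call a solid torus $U$ containing $\Gamma$ \emph{admissible} if it lies with some winding number $p\ge1$ in an $m$-knotted solid torus and
$$p\cdot\wrn(\Gamma,U)\ \ge\ \wrn(\Gamma,V).$$
The solid torus $V$ is admissible, and admissibility is preserved by isotopies fixing~$\Gamma$. An admissible $U$ is $m$-knotted, and $\Gamma$ is essential in it. So $\dd U$ is incompressible in $S^3\sm\Gamma$.

\begin{claim}\label{cl:split}
The graph $\Gamma$ is not split.
\end{claim}

\begin{proof}
Since $\dd V$ is incompressible, a splitting sphere could be chosen disjoint from $\dd V$. It would then lie in $V$ and bound a ball there. Any meridional disk can be moved off this ball. So the components of $\Gamma$ outside the ball would be essential in $V$, contrary to minimality.
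\end{proof}

Thus the diagram of $\Gamma$ is connected and $S^3\sm\Gamma$ is irreducible. Build $\mathcal T$ as in Section~\ref{sec:normal}, and choose an admissible $U$ whose boundary has least weight. Normalization does not increase weight, so we may assume that $\dd U$ is normal.

Let $A$ be a vertical annulus. Its two boundary curves are homotopic in $S^3\sm\Gamma$. So they are either both inessential in $\dd U$, or both essential and hence parallel. In either case $A$ separates $U$ into two parts, which we call its \emph{sides}.

\begin{claim}\label{cl:side}
Neither side of $A$ is an admissible solid torus.
\end{claim}

\begin{proof}
Suppose that the side $U'$ is admissible. Since $A$ has weight zero, the weight of $\dd U'$ is at most that of $\dd U$. Let $B$ be the component of $\mathcal B$ adjacent to~$A$. It contains a segment of an edge of $\mathcal T$ with both ends on $\dd U$.

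If $B$ lies on the other side of $A$, these two ends do not belong to $\dd U'$, so $\dd U'$ has smaller weight than~$\dd U$. If $B\subset U'$, then a vertical rectangle in $B$ joins $A$ to such a segment and otherwise misses the edges of~$\mathcal T$. Pushing $\dd U'$ across this rectangle lowers its weight by two and does not move~$\Gamma$. Both cases contradict the choice of~$U$.
\end{proof}

\begin{claim}\label{cl:handle}
The curves of $\dd A$ bound disjoint disks in $\dd U$. Consequently, one side of $A$ is a $2$-handle attached along $A$, and this side misses~$\Gamma$.
\end{claim}

\begin{proof}
Any ball in $U$ whose boundary misses $\Gamma$ is disjoint from $\Gamma$, because $\Gamma$ is essential and not split. So the second statement follows from the first. To prove the first, we exclude the three other possibilities.

\emph{The curves bound nested disks $D_2\subset D_1$.} Push the disk $A\cup D_2$ slightly into~$U$. Together with $D_1$, it bounds a ball in $U$, and this ball misses~$\Gamma$. Hence the side of $A$ that contains $D_2$ is isotopic to $U$ by an isotopy fixing~$\Gamma$. This contradicts Claim~\ref{cl:side}.

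\emph{The curves are meridians of $U$.} Take a meridional disk whose boundary misses $A$ and which meets $A$ in the fewest curves. An innermost subdisk, or the whole disk, lies in one side $U_1$, and its boundary is parallel in $\dd U_1$ to the core of~$A$. So $U_1$ is a solid torus whose meridian is the core of~$A$. Every meridional disk of $U_1$ becomes a meridional disk of $U$ after an isotopy near its boundary. Therefore $U_1$ has winding number one in $U$, and
$$\wrn(\Gamma,U)\ \le\ \wrn(\Gamma\cap U_1,U_1).$$
By minimality, $\Gamma\subset U_1$. Then $U_1$ is admissible, contrary to Claim~\ref{cl:side}.

\emph{The curves have winding number $q\ge1$ in $U$.} Then $A$ is parallel into~$\dd U$. Its sides are solid tori $U_1$ and $U_2$, with winding numbers $q$ and $1$ in~$U$. A meridional disk of $U$ can be assembled from $q$ parallel copies of any meridional disk of $U_1$ and one copy of any meridional disk of~$U_2$. Hence
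$$\wrn(\Gamma,U)\ \le\ q\cdot\wrn(\Gamma\cap U_1,U_1)+\wrn(\Gamma\cap U_2,U_2).$$
So $\Gamma\cap U_i$ is essential in $U_i$ for some~$i$, and by minimality $\Gamma\subset U_i$. The inequality now shows that $U_i$ is admissible, contrary to Claim~\ref{cl:side}.
\end{proof}

Any two of the $2$-handles given by Claim~\ref{cl:handle} are nested or disjoint. Remove the maximal ones from~$U$. The remainder $U_0$ is connected, contains $\Gamma$, and has no vertical annulus in its interior. So it consists of non-parallel handles, and its $0$- and $1$-handles determine a component $G$ of $G(U)$. Thus $U$ is obtained from a regular neighbourhood of $G$ by attaching $2$-handles along faces of $G(U)$ and then attaching $3$-handles.

Since $U$ is connected and has non-empty boundary, all $3$-handles can be cancelled against $2$-handles. The remaining handles give a sparse spine of $U$ with $1$-skeleton~$G$. Parts (a) and (b) of Lemma~\ref{L:normal} give the required bounds on $|G|$ and on diagrams of subgraphs.

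Finally, let $\Gamma$ be a knot. By Lemma~\ref{L:normal}(c), it is isotopic in $U_0$ to a curve in the neighbourhood of $G$ that runs over each $1$-handle $O(1)$ times. Hence $\wrn(\Gamma,U)=O(\wrn(G,U))$. Since $U$ is admissible, this gives the last inequality of assertion~(ii).

\section{Supports of meridional disks}\label{sec:supports}

In this section, $Y$ is a sparse spine of a solid torus $U$, and $G$ is its $1$-skeleton.

\subsection*{Definitions}
A set $S$ of edges of $G$ is a \emph{support} if some meridional disk meets $G$ only at interior points of edges from~$S$. By Dehn's lemma, it is enough that a meridian bound a singular disk with this property. A subgraph $H$ is essential if and only if the edges outside $H$ do not form a support.

A \emph{chain of length $t$} in a set of edges $S$ is a sequence of $t$ distinct faces in which any two consecutive faces share an edge of~$S$.

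We give all edges length one and measure the distance between edges from midpoint to midpoint. The \emph{ball} $B(e,r)$ is the set of edges at distance at most $r$ from the edge~$e$. Its \emph{boundary edges} are the edges outside it that share a vertex with it. A \emph{geodesic} is a sequence of edges $e_1,\dots,e_l$ in which $e_i$ and $e_j$ are at distance $|i-j|$.

\begin{lem}\label{L:small}
There is a function $f$ such that $\wrn(G,U)\le f(s)$ whenever $G$ has a support with at most $s$ edges.
\end{lem}

\begin{proof}
Let $S$ be such a support. Let $Y_S$ be obtained from $Y$ by deleting the open edges of $S$ and the open faces that traverse them. A meridional disk supported in $S$ meets $Y_S$ only in closed curves inside faces. Surgery along innermost such curves removes them. So $\dd U$ is compressible in the exterior $X$ of $Y_S$ in~$U$.

The manifold $X$ is built from $\dd U\times I$ by attaching handles dual to the deleted cells. There are at most $3s$ one-handles and at most $s$ two-handles. The attaching curves of the two-handles run over the one-handles at most $3s$ times in total. The graph $G$ meets $X$ in the cocores of the two-handles.

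A torus with boundedly many holes contains, up to homeomorphism, only finitely many systems of boundedly many disjoint arcs and curves. So for each $s$ there are only finitely many such handle decompositions up to homeomorphism. In each one where $\dd U$ is compressible, fix a compressing disk. Let $f(s)$ be the largest number of intersections of these disks with the cocores. A compressing disk for $\dd U$ is a meridional disk, so the lemma follows.
\end{proof}

Let $F$ be a set of faces and $S$ a set of edges. Declare two edges of $S$ related if they lie on a common face that is not in~$F$. The classes of the equivalence relation generated in this way are the \emph{$F$-classes} of~$S$.

\begin{lem}\label{L:classes}
If $S$ is a support and $F$ is a set of $k$ faces, then some union of at most $3k+3$ of the $F$-classes of $S$ is a support.
\end{lem}

\begin{proof}
Let $D$ be a meridional disk supported in $S$ and transverse to~$Y$. Let $Y'$ be $Y$ with the open faces of $F$ deleted, and let $R$ be a thin regular neighbourhood of~$Y'$. The surface $\Sigma=\dd R$ is a torus with $k$ tubes added, so it has genus $k+1$. It misses~$G$.

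The curves of $D\cap\Sigma$ cut $D$ into pieces. A piece outside $R$ misses~$G$. A piece inside $R$ is a neighbourhood of a component of $D\cap Y'$, so it meets edges from at most one $F$-class.

Each curve $\gamma$ of $D\cap\Sigma$ bounds a subdisk of~$D$. Let $P(\gamma)$ be the piece of this subdisk adjacent to~$\gamma$. Define the \emph{height} of $\gamma$ as the largest number of nested curves in the interior of the subdisk. The other boundary curves of $P(\gamma)$ have smaller height than~$\gamma$.

The curves are disjoint, so those that are essential in $\Sigma$ fall into at most $3k+3$ isotopy classes. From each isotopy class choose a representative $\gamma$ of least height. Let $S'$ be the union of the $F$-classes met by the pieces $P(\gamma)$ of these representatives.

We show by induction on height that every curve of $D\cap\Sigma$ bounds a singular disk meeting $G$ only in~$S'$. This is clear for a curve that is inessential in~$\Sigma$. An essential curve is isotopic in $\Sigma$ to a representative $\gamma$ of no greater height. The piece $P(\gamma)$ meets $G$ only in $S'$, and the inductive hypothesis applies to its other boundary curves.

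The piece containing $\dd D$ lies outside $R$. So $\dd D$ also bounds a singular disk meeting $G$ only in $S'$, and $S'$ is a support.
\end{proof}

\begin{lem}\label{L:chain}
A support without chains of length $t$ contains a support with at most $(3t+4)^{t+1}$ edges.
\end{lem}

\begin{proof}
Pass to a support $S$ that is minimal under inclusion. By Lemma~\ref{L:classes}, for any set $F$ of at most $t$ faces, $S$ has at most $3t+3$ $F$-classes.

Form an auxiliary graph whose vertices are the faces meeting $S$. Two faces are adjacent if they share an edge of~$S$. Take a depth-first search forest of this graph, and join its roots to one new root. The resulting tree has depth less than $t$, because there is no chain of length~$t$. Of any two adjacent faces, one is an ancestor of the other. So the faces through a given edge of $S$ lie on one path from the root. Assign the edge to the deepest of these faces, or to the new root if there are none. Every leaf receives an edge.

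For a node $v$, let $F$ consist of the faces on the path from the root to $v$, including~$v$. Each edge assigned to $v$ forms an $F$-class by itself. Edges assigned to descendants of different children of $v$ (the children included) lie in different $F$-classes. So $v$ has at most $3t+3$ children and at most $3t+3$ assigned edges. The bound follows.
\end{proof}

The last lemma says that a ball with few boundary edges can be sealed off by a few geodesics.

\begin{lem}\label{L:ball}
A ball $B$ with $k$ boundary edges contains a union $H_B$ of at most $11k+3$ geodesics with the following property. If $S$ is a support disjoint from $H_B$, then $S\sm B$ is a support.
\end{lem}

\begin{proof}
Let $Y_B$ be the subcomplex formed by $B$ and the faces lying entirely on~$B$. A face that traverses edges both in and outside $B$ traverses a boundary edge, so there are at most $3k$ such faces. Deleting them from $Y$ leaves a complex with first Betti number at most $3k+1$. In this complex, $Y_B$ meets the remaining cells only in vertices. Hence $\dim H_1(Y_B;\Q)\le3k+1$.

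Take a spanning tree of $B$ made of shortest paths from its centre. The fundamental cycles of this tree generate $H_1(Y_B;\Q)$, so at most $3k+1$ of them suffice. Each of these cycles, together with its path to the centre, is a union of three geodesics: two tree paths and one edge. Let $H_B$ be the union of these geodesics and of the tree paths to the at most $2k$ vertices of $B$ that lie on boundary edges. Then $H_B$ is connected.

Call an edge \emph{forbidden} if it lies in $H_B$ or outside $S\cup B$. Consider pairs $(R,D)$, where $D$ is a meridional disk missing the forbidden edges and $R$ is a compact connected submanifold of the interior of $U$ such that

-- $R$ contains $B$ in its interior, and $\dd R$ is transverse to $D$;

-- the map $H_1(H_B;\Q)\to H_1(R;\Q)$ is onto;

-- the intersection of $R$ with the union of the forbidden edges is connected.

\noindent
Such a pair exists: take a disk supported in $S$ and a regular neighbourhood of~$Y_B$. Choose a pair for which $D\cap\dd R$ has the fewest curves. Suppose that there is at least one curve, and let $\Delta$ be an innermost subdisk of~$D$.

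If $\Delta$ lies outside $R$, add a thin neighbourhood of $\Delta$ to~$R$. This preserves the three conditions and removes a curve.

If $\Delta$ lies in $R$, then it separates $R$, because it misses $H_B$ and $H_B$ generates $H_1(R;\Q)$. The forbidden edges meet $R$ on one side of $\Delta$ only. The other side $Z$ has $H_1(Z;\Q)=0$, so $\dd Z$ consists of spheres. Hence $\dd\Delta$ bounds a disk in $\dd R$ that misses the forbidden edges. Take a curve of $D\cap\dd R$ that is innermost in this disk, and replace the subdisk of $D$ that it bounds by a parallel copy of the subdisk of~$\dd R$. This again removes a curve.

Both cases contradict the choice of the pair. So $D$ misses $R$, and it meets $G$ only in edges of $S\sm B$.
\end{proof}

\section{A combinatorial lemma}\label{sec:comb}

The following lemma involves no topology. In it, $G$ is any finite connected graph with a family of closed walks, called faces, that together traverse each edge at most three times. Balls, geodesics, and chains are as in Section~\ref{sec:supports}.

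\begin{lem}\label{L:comb}
For every $\eps\in(0,1)$ there exists $t$ such that every such $G$ has a family of balls $B_j$ and a set of edges $L$ with the following properties.

{\rm(a)} Let $k_j$ be the number of boundary edges of $B_j$, and let $H_j$ be any union of at most $11k_j+3$ geodesics contained in~$B_j$. Then $L\cup\bigcup_jH_j$ has at most $\eps|G|$ edges.

{\rm(b)} The set of edges outside $L\cup\bigcup_jB_j$ has no chain of length~$t$.
\end{lem}

\begin{proof}
Put $\delta=\eps/4$ and $E=|G|$. For an edge $e$, define
$$M(e)=\sup_{r\ge1}\frac{|B(e,r)|}{r}.$$
Put $\theta=10^4/\delta$. The intervals $[\theta^i/5,\ 1450\,\theta^i/\delta]$ for $1\le i\le\lceil1/\delta\rceil$ are disjoint. So one of them contains $M(e)$ for at most $\delta E$ edges. Denote this interval by $[\Omega/5,\Omega']$. Then $\Omega'=1450\,\Omega/\delta$, and $\Omega$ is bounded in terms of~$\eps$. Call an edge \emph{thin} if $M(e)\le\Omega$, and \emph{thick} otherwise.

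\smallskip
\emph{Step 1. The balls.}
For a thick edge $e$, let $r(e)\ge1$ be the largest $r$ with $|B(e,r)|\ge\Omega r$. Going through the thick edges in order of decreasing $r(e)$, select a maximal family of disjoint balls $B(x_j,r_j)$, where $r_j=r(x_j)$. The balls $B(x_j,2r_j)$ cover all thick edges, and
\begin{equation}\label{eq:vitali}
\sum_j\Omega r_j\le E,\qquad |B(x_j,r)|\le\Omega r\quad\text{for all } r>r_j.
\end{equation}
The interval $[2r_j,4r_j)$ contains at least $r_j$ integers, and $|B(x_j,5r_j)|\le5\Omega r_j$. So for one of these integers, the ball of that radius about $x_j$ has at most $5\Omega$ boundary edges. Let $B_j$ be this ball. All edges outside $\bigcup B_j$ are thin.

\begin{claim}\label{cl:geod}
For any $H_j$ as in {\rm(a)}, the union $\bigcup H_j$ has at most $2\delta E$ edges.
\end{claim}

Indeed, if $e\in B_j$, then $B(e,5r_j)\supset B(x_j,r_j)$, and so $M(e)\ge\Omega/5$. By the choice of $\Omega$, at most $\delta E$ edges of $\bigcup B_j$ have $M(e)\le\Omega'$. It remains to count the edges of $\bigcup H_j$ with $M(e)>\Omega'$.

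For such an edge $e\in B_j$, choose $\rho_e\ge1$ with $|B(e,\rho_e)|>\Omega'\rho_e$. If $\rho_e\ge r_j$, then $B(e,\rho_e)\subset B(x_j,5\rho_e)$, which contradicts~\eqref{eq:vitali}. So $\rho_e<r_j$ and $B(e,\rho_e)\subset B(x_j,5r_j)$.

Now fix a geodesic in $B_j$. Among the balls $B(e,\rho_e)$ centred on it, select a maximal disjoint family in order of decreasing radius. The selected radii sum to at most $5\Omega r_j/\Omega'$. The balls of twice these radii cover all the edges in question. A ball of radius $2\rho$ centred on the geodesic contains at most $5\rho$ of its edges. So the geodesic has at most $25\Omega r_j/\Omega'$ edges with $M(e)>\Omega'$.

The set $H_j$ consists of at most $58\Omega$ geodesics. By~\eqref{eq:vitali}, the total number of such edges is at most $1450\,\Omega E/\Omega'=\delta E$. Claim~\ref{cl:geod} is proved.

\smallskip
\emph{Step 2. Broken faces.}
Put $R=48\Omega/\delta$. Let $|f|$ be the length of a face $f$, so that $\sum_f|f|\le3E$. We ignore faces of length zero. The \emph{scale} $\rho(f)$ is the least power of two that is at least~$|f|$.

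For each $\rho\in\{1,2,4,\dots\}$, we construct a random partition $\mathcal P_\rho$ of the thin edges. Take a maximal set of thin edges at pairwise distances greater than $R\rho$. Call them \emph{centres}, and put them in some order. Choose $\tau$ uniformly in $[R\rho,2R\rho]$, and assign each thin edge to the first centre within distance $\tau$ of it. The cells of $\mathcal P_\rho$ have diameter at most $4R\rho$.

A face $f$ is \emph{broken} if, for some $\rho\ge\rho(f)$, it has thin edges in two different cells of~$\mathcal P_\rho$.

Fix $\rho\ge\rho(f)$ and a thin edge $e$ of~$f$. If $\mathcal P_\rho$ separates the thin edges of $f$, then some centre has some but not all of them within distance~$\tau$. This centre is within $3R\rho$ of~$e$. For a given centre, the probability of this event is at most $|f|/(R\rho)$.

We may assume that there are at least two centres. The balls of radius $R\rho/2$ about the centres are disjoint, and each has at least $R\rho/2$ edges because $G$ is connected. For centres within $3R\rho$ of $e$, these balls lie in $B(e,4R\rho)$, which has at most $4\Omega R\rho$ edges. So at most $8\Omega$ centres are relevant. Therefore $f$ is broken with probability at most
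$$\sum_{\rho\ge\rho(f)}\frac{8\Omega|f|}{R\rho}\ \le\ \frac{16\Omega}{R}.$$
The expected number of edges on broken faces is at most $48\Omega E/R=\delta E$. We fix partitions for which the actual number is at most $\delta E$.

\smallskip
\emph{Step 3. Deep edges.}
Say that an edge is \emph{near} a face $f$ if it is within distance $4R\rho(f)$ of an edge of~$f$. Any two edges near $f$ are within distance $18R|f|$ of each other. So at most $18\Omega R|f|$ thin edges are near~$f$.

Put $\omega=\lceil54\Omega R/\delta\rceil$, and call a thin edge \emph{deep} if it is near more than $\omega$ faces. Summing over the faces shows that there are at most $\delta E$ deep edges.

Let $L$ consist of the deep edges and the edges of broken faces. Then $|L|\le2\delta E$, and (a) follows from Claim~\ref{cl:geod}.

\smallskip
\emph{Step 4. Chains.}
Suppose that the set of edges outside $L\cup\bigcup B_j$ has a chain of length $2^{\omega+2}$. For each pair of consecutive faces in the chain, fix a shared edge from this set and call it a \emph{link}. The links are thin and not deep, and no face of the chain is broken.

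Let $f$ be a face of the chain with the largest scale, say~$\rho$. Each face of the chain has all its thin edges in one cell of $\mathcal P_\rho$. Consecutive faces share a link, so this cell is the same for all of them. Hence every link is near~$f$.

Delete $f$, keep the longer of the two remaining subchains, and repeat the argument. After $\omega$ deletions, the remaining subchain still has at least two faces. Any of its links is near the $\omega$ deleted faces, and also near a face of largest scale in this subchain. So that link is deep, a contradiction.

Since $\omega$ is bounded in terms of $\eps$, this proves~(b).
\end{proof}

\section{Proof of assertion $\rm(iii)$ of Proposition~\ref{P}}\label{sec:iii}

We may assume that $\eps<1$. Take $t$, the balls $B_j$, and the set $L$ from Lemma~\ref{L:comb}. For each $j$, let $H_j=H_{B_j}$ be given by Lemma~\ref{L:ball}. Put $H=L\cup\bigcup_jH_j$. By Lemma~\ref{L:comb}(a), we have $|H|\le\eps|G|$.

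Suppose that $H$ is not essential. Then the edges outside $H$ form a support. Apply Lemma~\ref{L:ball} to the balls $B_j$ one after another; they need not be disjoint for this. We find that the edges outside $L\cup\bigcup B_j$ form a support.

By Lemma~\ref{L:comb}(b), this support has no chain of length~$t$. By Lemma~\ref{L:chain}, it contains a support with at most $s=(3t+4)^{t+1}$ edges. By Lemma~\ref{L:small}, we have $\wrn(G,U)\le f(s)$.

The number $s$ depends on $\eps$ only. So assertion~(iii) holds with $W=f(s)+1$. This completes the proof of Proposition~\ref{P}, and hence of Theorems~\ref{T1} and~\ref{T2}.

\section{Addendum: Iterated satellites}\label{sec:add}

Theorem~\ref{T1} also applies to patterns of small wrapping number, provided that enough of them are composed.

\begin{cor}\label{C2}
There is an absolute constant $d_0$ with the following property. Let $K_0,K_1,\dots,K_d$ be knots, with $d\ge d_0$, such that each $K_i$ with $i\ge1$ is a satellite of $K_{i-1}$ with wrapping number at least two. Then
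$$\crn(K_d)\ \ge\ 2^{\lfloor d/d_0\rfloor}\crn(K_0).$$
\end{cor}

\begin{proof}
Let $w_0$ be given by Theorem~\ref{T1} for $\lambda=2$, and choose $d_0\ge1$ with $2^{d_0}\ge w_0$. Wrapping numbers multiply when satellite constructions are composed~\cite{Schu53}. So if $j-i\ge d_0$, then $K_j$ is a satellite of $K_i$ with wrapping number at least $w_0$, and $\crn(K_j)\ge2\crn(K_i)$. Divide the $d$ steps into $\lfloor d/d_0\rfloor$ consecutive blocks of at least $d_0$ steps each, and apply this inequality to every block.
\end{proof}

For example, the $d_0$-fold Whitehead double of any non-trivial knot, with arbitrary twisting at each stage, has a larger crossing number than the knot itself.

\begin{thebibliography}{Schu54}

\bibitem[Ad94]{Ad94}
C.~C. Adams, \emph{The Knot Book}, W.~H. Freeman, New York, 1994.

\bibitem[BaM24]{BaM24}
K.~L. Baker and K.~Motegi, \emph{The stable crossing number of a twist family of knots and the satellite crossing number conjecture}, preprint, 2024.

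\bibitem[BM19]{BM19}
Yu.~Belousov and A.~Malyutin, \emph{Hyperbolic knots are not generic}, arXiv:1908.06187.

\bibitem[CKR05]{CKR05}
G.~C\u{a}linescu, H.~Karloff, and Y.~Rabani, \emph{Approximation algorithms for the $0$-extension problem}, SIAM J. Comput. \textbf{34} (2005), 358--372.

\bibitem[FH91]{FH91}
M.~H. Freedman and Z.-X. He, \emph{Divergence-free fields: energy and asymptotic crossing number}, Ann. of Math. (2) \textbf{134} (1991), 189--229.

\bibitem[Hem76]{Hem76}
J.~Hempel, \emph{$3$-Manifolds}, Princeton University Press, 1976.

\bibitem[K3]{K3}
R.~\.{I}. Baykur, R.~C. Kirby, and D.~Ruberman (eds.), \emph{K3: A new problem list in low-dimensional topology}.

\bibitem[KL23]{KL23}
E.~Kalfagianni and C.~R.~S. Lee, \emph{Jones diameter and crossing number of knots}, Adv. Math. \textbf{417} (2023).

\bibitem[KM24]{KM24}
E.~Kalfagianni and R.~McConkey, \emph{Crossing numbers of cable knots}, Bull. Lond. Math. Soc. \textbf{56} (2024).

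\bibitem[Ket26]{Ket26}
S.~Ketchell, \emph{The crossing number and arc index of satellite knots}, arXiv:2609.20900.

\bibitem[Kir97]{Kir97}
R.~Kirby (ed.), \emph{Problems in low-dimensional topology}, in: Geometric Topology (Athens, GA, 1993), Amer. Math. Soc., 1997, 35--473.

\bibitem[La09]{La09}
M.~Lackenby, \emph{The crossing number of composite knots}, J. Topol. \textbf{2} (2009), 747--768.

\bibitem[La14]{La14}
M.~Lackenby, \emph{The crossing number of satellite knots}, Algebr. Geom. Topol. \textbf{14} (2014), 2379--2409.

\bibitem[LR99]{LR99}
T.~Leighton and S.~Rao, \emph{Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms}, J. ACM \textbf{46} (1999), 787--832.

\bibitem[Mal16]{Mal16}
A.~Malyutin, \emph{On the question of genericity of hyperbolic knots}, arXiv:1612.03368.

\bibitem[Mat07]{Mat07}
S.~Matveev, \emph{Algorithmic Topology and Classification of $3$-Manifolds}, 2nd ed., Springer, 2007.

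\bibitem[NO12]{NO12}
J.~Ne\v{s}et\v{r}il and P.~Ossona de Mendez, \emph{Sparsity: Graphs, Structures, and Algorithms}, Springer, 2012.

\bibitem[Schu53]{Schu53}
H.~Schubert, \emph{Knoten und Vollringe}, Acta Math. \textbf{90} (1953), 131--286.

\bibitem[Schu54]{Schu54}
H.~Schubert, \emph{\"Uber eine numerische Knoteninvariante}, Math. Z. \textbf{61} (1954), 245--288.

\end{thebibliography}

\end{document}
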